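\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{quest}[thm]{Question}
\newtheorem{example}[thm]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\En}{\mathcal E}
\newcommand{\Do}{\mathcal D}
\newcommand{\M}{\mathbf M}
\newcommand{\I}{\mathbf I}
\newcommand{\bary}{\operatorname{bar}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\spt}{\operatorname{spt}}

\begin{document}

\title[Kirszbraun's theorem and uniform convexity]{Kirszbraun's theorem for uniformly convex metric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an extension theorem for Lipschitz maps from spaces of Markov type $2$ to $2$-uniformly convex geodesic spaces. Neither geodesics nor barycenters in the target are assumed to depend on their data in a Lipschitz way, and the Lipschitz constant grows at most by the product of the two structural constants. For maps between Lebesgue spaces this is the bound conjectured by Naor, Peres, Schramm and Sheffield. We deduce that every complete $2$-uniformly convex space satisfies a quadratic isoperimetric inequality for curves and isoperimetric inequalities of Euclidean type in all dimensions.
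\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
By Kirszbraun's theorem \cite{Kir34}, a Lipschitz map from a subset of a Hilbert space to a Hilbert space extends to the whole space with the same Lipschitz constant. The theorem has been generalized along two lines.

Lang and Schroeder \cite{LS97} showed that it remains true if the source has non-negative curvature and the target is a complete CAT(0) space. Their proof adds one point at a time, which is possible because nothing is lost in a single step.

Ball \cite{Bal92} found a method which adds all points at once. It applies to sources of Markov type $2$ and to $2$-uniformly convex Banach targets. Naor, Peres, Schramm and Sheffield \cite{NPSS06} proved that $L^r$ has Markov type $2$ for $2\leq r<\infty$. They concluded that, for $1<q\leq 2$, Lipschitz maps from subsets of $L^r$ to $L^q$ extend at the cost of the factor $24\sqrt{(r-1)/(q-1)}$. They also conjectured that the number $24$ can be dropped, so that the statement would contain Kirszbraun's theorem.

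Mendel and Naor \cite{MN13} carried Ball's method over to non-linear targets, again with an additional universal factor. The method rests on the Hahn--Banach theorem and first produces a measure-valued map. In order to return to the target, they assume that it has a barycenter map which is Lipschitz for a Wasserstein distance. Such maps exist in Busemann convex spaces \cite{Nav13}. Uniform convexity by itself, however, only gives H\"older estimates for geodesics and barycenters. For the same reason the usual cone construction is not available. To our knowledge, it has not even been known whether $2$-uniformly convex spaces satisfy a quadratic isoperimetric inequality.

The purpose of this paper is to show that neither the Lipschitz barycenters nor the universal factor are needed.

\subsection{Setting and main result}
Let $p\geq 2$ and $K\geq 1$. A complete geodesic space $Y$ is called \emph{$p$-uniformly convex with constant $K$} if
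\begin{equation}\label{eq:convex}
d(z,\gamma_t)^p\leq (1-t)\,d(z,\gamma_0)^p+t\,d(z,\gamma_1)^p-\frac{t(1-t)}{K^p}\,d(\gamma_0,\gamma_1)^p
\end{equation}
for all $z\in Y$, all constant speed geodesics $\gamma\colon[0,1]\to Y$ and all $t\in[0,1]$, cf.\ \cite{Oht07}, \cite{NS11}. For $p=2$ and $K=1$ these are the complete CAT(0) spaces. Further examples are recalled in Section~\ref{sec:examples}.

For a metric space $X$, let $M^c_p(X)\in[0,\infty]$ be the infimum of all $M$ with the following property. For every stationary, reversible, continuous time Markov chain $(Z_t)_{t\geq 0}$ on a finite set $V$, every map $x\colon V\to X$ and every $t>0$,
\begin{equation}\label{eq:type}
\EE\, d(x(Z_t),x(Z_0))^p\leq M^p\cdot t\cdot\lim_{s\downarrow 0}\frac 1s\,\EE\, d(x(Z_s),x(Z_0))^p .
\end{equation}
This is the continuous time version of Ball's Markov type constant $M_p(X)$, and one always has $M_p^c(X)\leq M_p(X)$; see Section~\ref{sec:type}.

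\begin{thm}\label{thm:main}
Let $X$ be a metric space with $M_p^c(X)<\infty$ and let $Y$ be $p$-uniformly convex with constant $K$. Let $A\subset X$ be non-empty and let $f\colon A\to Y$ be $L$-Lipschitz. Assume one of the following:
\begin{enumerate}
\item the image $f(A)$ is relatively compact;
\item $Y$ is a $1$-Lipschitz retract of each of its ultrapowers.
\end{enumerate}
Then $f$ has an extension $X\to Y$ with Lipschitz constant at most
$$K\cdot M^c_p(X)\cdot L .$$
If neither condition is assumed, such an extension exists with values in an ultrapower of $Y$.
\end{thm}

Condition (2) holds whenever the uniformly convex space $Y$ is proper, a Banach space or CAT(0). We do not know whether the ultrapower can be avoided in all cases.

\subsection{Explicit constants}
A Banach space $X$ is \emph{$2$-uniformly smooth with constant $S$} if
\begin{equation}\label{eq:smooth}
\|x+y\|^2+\|x-y\|^2\leq 2\|x\|^2+2S^2\|y\|^2
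\end{equation}
for all $x,y\in X$. In continuous time, the arguments of \cite{NPSS06} and of Ohta \cite{Oht09} lose their numerical factors:

\begin{prop}\label{prop:type}
If $X$ is a $2$-uniformly smooth Banach space with constant $S$, then $M_2^c(X)\leq S$. If $X$ is a complete geodesic space of non-negative curvature in the sense of Alexandrov, then $M_2^c(X)\leq 1$.
\end{prop}

Thus Theorem~\ref{thm:main} contains the theorems of Kirszbraun and of Lang--Schroeder quoted above, with their exact constant. It also confirms the conjecture from \cite{NPSS06}:

\begin{cor}\label{cor:npss}
Let $1<q\leq 2\leq r<\infty$. Every $L$-Lipschitz map from a subset of $L^r$ to $L^q$ has an extension $L^r\to L^q$ with Lipschitz constant at most
$$\sqrt{\frac{r-1}{q-1}}\cdot L .$$
\end{cor}

\subsection{Isoperimetric inequalities}
The next two results hold without any assumption on ultrapowers.

\begin{cor}\label{cor:disc}
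Let $Y$ be $2$-uniformly convex with constant $K$. For every $n$, each $L$-Lipschitz map from the unit sphere $S^n\subset\R^{n+1}$ to $Y$ has a $KL$-Lipschitz extension to the unit ball. Every closed curve of length $l$ in $Y$, parametrized with constant speed, bounds a Lipschitz disc of parametrized Hausdorff area at most $\frac{K^2}{2\pi}\cdot l^2$.
\end{cor}

Gromov \cite{Gro83} and Wenger \cite{Wen05} derived isoperimetric inequalities in higher dimensions from cone inequalities. We do not know cone inequalities in our setting, but Theorem~\ref{thm:main} can take their place. Denote by $\I_k(Y)$ the group of integral $k$-currents in the sense of \cite{AK00}, and by $\M$ the mass.

\begin{thm}\label{thm:currents}
Let $Y$ be $2$-uniformly convex with constant $K$ and let $k\geq 1$. For every $T\in\I_k(Y)$ with $\partial T=0$ there exists $S\in\I_{k+1}(Y)$ with $\partial S=T$ and
$$\M(S)\leq C\cdot\M(T)^{1+\frac1k},$$
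where $C$ depends only on $k$ and $K$.
\end{thm}

\subsection{The two ingredients}
As in \cite{Bal92} and \cite{MN13}, we first bound a weighted average of the distances in the image of a finite set. Given the weights, we send each point to the barycenter of its harmonic measure. Extensions of this kind are familiar from \cite{DE86}, and barycenters along Markov chains are estimated in \cite{NS11} and \cite{MN13}. The variance inequality bounds the energy of our map with exactly the constant $K^p$.

The map depends \emph{continuously} on the weights. This allows us to replace the Hahn--Banach theorem by Brouwer's fixed point theorem, in the form used for the existence of market equilibria \cite{Deb56}. We obtain one choice of weights for which the barycentric map satisfies all Lipschitz conditions simultaneously. Different maps never have to be averaged, and this is why no Lipschitz barycenter is required. For the addition of a single point, minimax arguments go back at least to Minty \cite{Min70}.

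\subsection{Structure of the paper}
Section~\ref{sec:prelim} recalls ultrapowers, barycenters and finite networks. Section~\ref{sec:type} deals with the source and contains the proof of Proposition~\ref{prop:type}. Section~\ref{sec:finite} deals with the target and solves the extension problem for finite sets. Theorem~\ref{thm:main} and its corollaries are proved in Section~\ref{sec:proofs}, and Theorem~\ref{thm:currents} in Section~\ref{sec:currents}. We close with some examples and questions.

\section{Preliminaries}\label{sec:prelim}

\subsection{Basic notation}
All distances are denoted by $d$, and $B(x,r)$ is the open ball of radius $r$ around $x$. A set is \emph{$r$-separated} if its distinct points have distance at least $r$. For a compact metric space $C$, we denote by $\mathcal P(C)$ the set of Borel probability measures on $C$ with the weak topology. It is compact and metrizable. If $x$ is a map defined on a finite set, we write $x_i$ for $x(i)$.

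\subsection{Ultrapowers}\label{subsec:ultra}
Let $\mathcal U$ be an ultrafilter on some index set. The ultrapower $Y_{\mathcal U}$ of a metric space $Y$ consists of the bounded families $(y_\alpha)$ in $Y$, with the distance $\lim_{\mathcal U}d(y_\alpha,y'_\alpha)$. Families at distance $0$ are identified. The constant families form an isometric copy of $Y$.

If $Y$ is proper, then $Y_{\mathcal U}=Y$. A uniformly convex Banach space is reflexive, so the weak limit along $\mathcal U$ defines a $1$-Lipschitz retraction $Y_{\mathcal U}\to Y$. If $Y$ is complete and CAT(0), then it is a complete convex subset of the CAT(0) space $Y_{\mathcal U}$, and the nearest point projection is such a retraction \cite[Proposition~II.2.4]{BH99}.

\subsection{Barycenters}
The following facts are standard, cf.\ \cite{Stu03}, \cite{NS11}, \cite{Kuw14}. We include the proof since the constant matters.

\begin{lem}\label{lem:bary}
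Let $Y$ be $p$-uniformly convex with constant $K$ and let $C\subset Y$ be compact. For $\mu\in\mathcal P(C)$, the function $F_\mu(y)=\int d(y,z)^p\,d\mu(z)$ has a unique minimum point $\bary(\mu)\in Y$, and
\begin{equation}\label{eq:variance}
K^{-p}\,d(y,\bary(\mu))^p\leq F_\mu(y)-F_\mu(\bary(\mu))
\end{equation}
for all $y\in Y$. The map $\bary\colon\mathcal P(C)\to Y$ is continuous. In particular, its image $\widehat C$ is compact.
\end{lem}

\begin{proof}
Integrating \eqref{eq:convex} gives
$$F_\mu(\gamma_t)\leq(1-t)F_\mu(\gamma_0)+tF_\mu(\gamma_1)-K^{-p}\,t(1-t)\,d(\gamma_0,\gamma_1)^p .$$
The case $t=\frac12$ shows that every minimizing sequence is Cauchy. Hence there is a unique minimum point. Let $\gamma$ run from this point to $y$ and use $F_\mu(\gamma_t)\geq F_\mu(\gamma_0)$. Dividing by $t$ and letting $t\to0$, we obtain \eqref{eq:variance}.

Set $\varphi_\mu(z)=d(\bary(\mu),z)^p$ for $z\in C$. By \eqref{eq:variance} we have $d(\bary(\mu),z)\leq K\diam C$ on $C$. Thus the functions $\varphi_\mu$ are uniformly bounded and uniformly Lipschitz, so they form a relatively compact family of continuous functions on $C$. Adding two instances of \eqref{eq:variance} yields
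$$2K^{-p}\,d(\bary(\mu),\bary(\nu))^p\leq\int(\varphi_\nu-\varphi_\mu)\,d(\mu-\nu).$$
If $\nu\to\mu$ weakly, then integrals converge uniformly over any relatively compact family of functions. Hence the right hand side tends to $0$.
\end{proof}

\subsection{Networks}\label{subsec:networks}
A \emph{network} is a finite set $V$ with weights $w_{ij}=w_{ji}\geq0$, where $w_{ii}=0$. We call it \emph{positive} if $w_{ij}>0$ for all $i\neq j$. The \emph{energy} of a map $x$ from $V$ to a metric space is
$$\En_w(x)=\sum_{i,j\in V}w_{ij}\,d(x_i,x_j)^p .$$

Let the network be positive and let $B\subset V$ be non-empty. By the maximum principle, the linear system
\begin{equation}\label{eq:harmonic}
h_a=\delta_a\quad(a\in B),\qquad\sum_{j\in V}w_{ij}\,(h_j-h_i)=0\quad(i\in V\setminus B)
\end{equation}
for vectors $h_i\in\R^V$ has a unique solution, and each $h_i$ is a probability measure supported on $B$. We call it the \emph{harmonic measure} of $i$. By Cramer's rule it depends continuously on $w$. The \emph{boundary energy} of a map $g$ from $B$ to a metric space is
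$$\Do_w(g)=\sum_{a,b\in B}\Big(\sum_{j\in V}w_{aj}\,h_j(b)\Big)\,d(g_a,g_b)^p .$$
For $p=2$ this is a discrete version of the Douglas integral.

\section{Markov type in continuous time}\label{sec:type}

\subsection{Matrix form of the definition}
Given a network $(V,w)$ and masses $m_i>0$, set
$$(\Delta g)_i=\frac1{m_i}\sum_{j\in V}w_{ij}\,(g_j-g_i),\qquad P_t=e^{t\Delta}.$$
The matrices $P_t$ are stochastic and satisfy $m_iP_t(i,j)=m_jP_t(j,i)$. After states of mass $0$ are discarded, every chain as in \eqref{eq:type} arises in this way, and \eqref{eq:type} reads
\begin{equation}\label{eq:psi}
\psi(t):=\sum_{i,j\in V}m_i\,P_t(i,j)\,d(x_i,x_j)^p\leq M^p\cdot t\cdot\En_w(x).
\end{equation}
Indeed, $\psi(0)=0$ and $\psi'(0)=\En_w(x)$. Multiplying $m$ and $w$ by the same constant does not affect \eqref{eq:psi}. We may therefore impose or drop the normalization $\sum m_i=1$ at will.

For small $\tau>0$, the matrix $Q=\mathrm{Id}+\tau\Delta$ is stochastic and reversible with respect to $m$, and
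\begin{equation}\label{eq:step}
\sum_{i,j}m_i\,Q(i,j)\,d(x_i,x_j)^p=\tau\cdot\En_w(x).
\end{equation}

Ball's constant $M_p(X)$ is the infimum of all $M$ such that
$$\EE\,d(x(Z_n),x(Z_0))^p\leq M^p\cdot n\cdot\EE\,d(x(Z_1),x(Z_0))^p$$
for all finite, stationary, reversible chains in discrete time, all maps $x$ and all $n$. The matrix $P_t$ is the average of the powers $Q^n$ with respect to the Poisson distribution of mean $t/\tau$. Hence \eqref{eq:step} gives $M_p^c(X)\leq M_p(X)$.

\subsection{Uniformly smooth Banach spaces}
We prove the first part of Proposition~\ref{prop:type}. Let $X$ satisfy \eqref{eq:smooth}.

Fix $x,y\in X$ and let $\varphi\in X^*$ be a subgradient of the convex function $\|\cdot\|^2$ at $x$. By \eqref{eq:smooth}, the continuous function
$$g(s)=\|x+sy\|^2-\|x\|^2-s\,\varphi(y)-S^2s^2\|y\|^2$$
is midpoint concave, hence concave. Moreover, $g(0)=0$ and $g(s)\geq-S^2s^2\|y\|^2$. Thus $g(1)\leq-g(-s)/s\leq S^2s\|y\|^2$ for all $s>0$. It follows that
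$$\|x+y\|^2\leq\|x\|^2+\varphi(y)+S^2\|y\|^2 .$$
By conditioning and induction, every finitely valued martingale difference sequence $D_1,\dots,D_n$ in $X$ therefore satisfies
\begin{equation}\label{eq:martingale}
\EE\,\Big\|\sum_{k=1}^nD_k\Big\|^2\leq S^2\sum_{k=1}^n\EE\,\|D_k\|^2 .
\end{equation}

Following \cite{NPSS06}, we now use the forward and backward martingales of Lyons and Zheng \cite{LZ88}. Let $w$, $m$, $x\colon V\to X$ and $t$ be as in \eqref{eq:psi}, with $p=2$ and $\sum m_i=1$. For large $n$ put $\tau=t/n$, and let $Z_0,\dots,Z_n$ be the stationary chain with transition matrix $Q=\mathrm{Id}+\tau\Delta$. Write $\xi_k=x(Z_k)$, $v=\Delta x$ and $c=\max_i\|v_i\|$. Define
$$D_k=\xi_k-\xi_{k-1}-\tau\,v(Z_{k-1}),\qquad D_k'=\xi_{k-1}-\xi_k-\tau\,v(Z_k).$$
Then $D_1,\dots,D_n$ is a martingale difference sequence. By reversibility, so is $D_n',\dots,D_1'$. By \eqref{eq:step}, each $D_k$ and each $D'_k$ has $L^2$-norm at most $\sqrt{\tau\En_w(x)}+\tau c$. Finally,
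$$2(\xi_n-\xi_0)=\sum_{k=1}^nD_k-\sum_{k=1}^nD_k'-\tau\big(v(Z_n)-v(Z_0)\big).$$
From \eqref{eq:martingale} we obtain
$$\big(\EE\,\|\xi_n-\xi_0\|^2\big)^{1/2}\leq S\sqrt n\,\Big(\sqrt{\tau\En_w(x)}+\tau c\Big)+\tau c .$$
As $n\to\infty$ we have $Q^n\to P_t$, while the right hand side converges to $S\sqrt{t\,\En_w(x)}$. This proves \eqref{eq:psi} with $M=S$.

\subsection{Non-negative curvature}
For the second part of Proposition~\ref{prop:type} we use the doubling argument of \cite{Oht09}. In a complete geodesic space of non-negative curvature, any points $z,x_1,\dots,x_n$ and any probability vector $\nu$ satisfy
$$\sum_{i,j}\nu_i\nu_j\,d(x_i,x_j)^2\leq2\sum_i\nu_i\,d(z,x_i)^2 ,$$
see \cite{LS97}, \cite{Stu99}. Apply this to $z=x_k$ and $\nu=P_t(k,\cdot)$, multiply by $m_k$ and sum over $k$. Since
$$m_i\,P_{2t}(i,j)=\sum_km_k\,P_t(k,i)\,P_t(k,j),$$
we get $\psi(2t)\leq2\psi(t)$. Hence $\psi(t)\leq2^n\psi(2^{-n}t)$ for all $n$, and the right hand side converges to $t\,\psi'(0)=t\,\En_w(x)$. This finishes the proof of Proposition~\ref{prop:type}.

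\subsection{The boundary energy}
The source enters the proof of Theorem~\ref{thm:main} only through the following inequality.

\begin{prop}\label{prop:trace}
Assume that $M=M^c_p(X)$ is finite. Let $(V,w)$ be a positive network and let $B\subset V$ be non-empty. Then every map $x\colon V\to X$ satisfies
$$\Do_w(x|_B)\leq M^p\cdot\En_w(x).$$
\end{prop}

\begin{proof}
For $\varepsilon>0$, choose the masses $m_a=1/\varepsilon$ for $a\in B$ and $m_i=\varepsilon$ for $i\notin B$. Consider the stochastic matrix
$$R^\varepsilon=\int_0^\infty e^{-t}P_t\,dt=(\mathrm{Id}-\Delta)^{-1}$$
and denote its rows by $R_i^\varepsilon$. Integration of \eqref{eq:psi} gives
\begin{equation}\label{eq:resolvent}
\sum_{a,b\in B}m_a\,R^\varepsilon_a(b)\,d(x_a,x_b)^p\leq M^p\cdot\En_w(x).
\end{equation}
The identity $R^\varepsilon-\mathrm{Id}=\Delta R^\varepsilon$ means that
\begin{equation}\label{eq:rows}
m_i\,(R_i^\varepsilon-\delta_i)=\sum_{j\in V}w_{ij}\,(R^\varepsilon_j-R^\varepsilon_i)
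\end{equation}
for all $i\in V$. The right hand side is bounded independently of $\varepsilon$. Therefore $R^\varepsilon_a\to\delta_a$ for $a\in B$ as $\varepsilon\to0$. For $i\notin B$ the left hand side tends to $0$. Thus every subsequential limit of the rows solves \eqref{eq:harmonic}, and so $R^\varepsilon_i\to h_i$ for all $i$.

For distinct $a,b\in B$, equation \eqref{eq:rows} now shows that
$$m_a\,R_a^\varepsilon(b)\to\sum_{j\in V}w_{aj}\,h_j(b).$$
Hence the left hand side of \eqref{eq:resolvent} converges to $\Do_w(x|_B)$.
\end{proof}

\section{Extension to finite sets}\label{sec:finite}
Throughout this section, $Y$ is $p$-uniformly convex with constant $K$.

\subsection{Barycenters of harmonic measures}
Let $(V,w)$ be a positive network, let $B\subset V$ be non-empty and let $g\colon B\to Y$ be a map. Define $u^w\colon V\to Y$ by
$$u^w_i=\bary\Big(\sum_{b\in B}h_i(b)\,\delta_{g_b}\Big).$$
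The map $u^w$ extends $g$ and takes values in the compact set $\widehat{g(B)}$. It depends continuously on $w$, by Lemma~\ref{lem:bary} and Subsection~\ref{subsec:networks}.

\begin{prop}\label{prop:energy}
We have $\En_w(u^w)\leq K^p\cdot\Do_w(g)$.
\end{prop}

\begin{proof}
Write $u=u^w$ and $F_i(y)=\sum_{b\in B}h_i(b)\,d(y,g_b)^p$. By \eqref{eq:variance},
$$K^{-p}\,d(u_i,u_j)^p\leq F_j(u_i)-F_j(u_j)$$
for all $i,j\in V$. Multiply by $w_{ij}$ and sum. By the symmetry of the weights, we may replace $F_j(u_j)$ by $F_i(u_i)$ in the sum. Thus
$$K^{-p}\,\En_w(u)\leq\sum_{i\in V}\ \sum_{j\in V}w_{ij}\,\big(F_j(u_i)-F_i(u_i)\big).$$
For $i\notin B$, the inner sum vanishes by \eqref{eq:harmonic}, because $F_j$ depends linearly on $h_j$. For $i=a\in B$ we have $u_a=g_a$ and $F_a(u_a)=0$. Hence the right hand side equals
$$\sum_{a\in B}\sum_{j\in V}w_{aj}\,F_j(g_a)=\Do_w(g). \qedhere$$
\end{proof}

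\subsection{Choosing the weights}
The next lemma is the single-valued case of the Gale--Nikaido--Debreu lemma \cite{Deb56}. We recall its usual proof.

\begin{lem}\label{lem:equilibrium}
Let $\Sigma\subset\R^N$ be the simplex of probability vectors and let $\delta\in\R$. Let $\Phi\colon\Sigma\to\R^N$ be a continuous map with $\langle\lambda,\Phi(\lambda)\rangle\leq\delta$ for all $\lambda\in\Sigma$. Then there exists $\lambda\in\Sigma$ such that all coordinates of $\Phi(\lambda)$ are at most $\delta$.
\end{lem}

\begin{proof}
Subtracting $\delta$ from each coordinate, we may assume $\delta=0$. Let $\Phi^+$ be the coordinatewise positive part of $\Phi$ and let $\sigma$ be the sum of its coordinates. By Brouwer's theorem, the map
$$\lambda\mapsto\frac{\lambda+\Phi^+(\lambda)}{1+\sigma(\lambda)}$$
has a fixed point $\lambda\in\Sigma$. At this point $\Phi^+=\sigma\lambda$, and therefore
$$|\Phi^+|^2=\langle\Phi^+,\Phi\rangle=\sigma\cdot\langle\lambda,\Phi\rangle\leq0. \qedhere$$
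\end{proof}

\begin{prop}\label{prop:finite}
Assume that $M=M_p^c(X)$ is finite. Let $V\subset X$ be finite, let $B\subset V$ be non-empty and let $g\colon B\to Y$ be $L$-Lipschitz. Then $g$ has a $KML$-Lipschitz extension $u\colon V\to\widehat{g(B)}$.
\end{prop}

\begin{proof}
We may assume that $V$ has at least two points. Set $\Lambda=KML$ and let $x\colon V\to X$ be the inclusion. By Propositions~\ref{prop:energy} and~\ref{prop:trace}, every positive network on $V$ satisfies
\begin{equation}\label{eq:average}
\En_w(u^w)\leq K^p\,\Do_w(g)\leq K^pL^p\,\Do_w(x|_B)\leq\Lambda^p\,\En_w(x).
\end{equation}

Let $\Sigma$ be the simplex of probability vectors $\lambda=(\lambda_{ij})$ indexed by the two-element subsets $\{i,j\}$ of $V$. Fix $\varepsilon>0$. For $\lambda\in\Sigma$, consider the positive network with weights $w_{ij}=\lambda_{ij}+\varepsilon$ and put
$$\Phi_{ij}(\lambda)=d(u^w_i,u^w_j)^p-\Lambda^p\,d(x_i,x_j)^p .$$
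The map $\Phi$ is continuous on $\Sigma$. Inequality \eqref{eq:average} says that $\sum_{\{i,j\}}(\lambda_{ij}+\varepsilon)\,\Phi_{ij}(\lambda)\leq0$. Hence
$$\langle\lambda,\Phi(\lambda)\rangle\leq-\varepsilon\sum_{\{i,j\}}\Phi_{ij}(\lambda)\leq\varepsilon c,\qquad\text{where }c=\Lambda^p\sum_{\{i,j\}}d(x_i,x_j)^p .$$
Lemma~\ref{lem:equilibrium} provides an extension $u^\varepsilon\colon V\to\widehat{g(B)}$ of $g$ with
$$d(u^\varepsilon_i,u^\varepsilon_j)^p\leq\Lambda^p\,d(x_i,x_j)^p+\varepsilon c$$
for all $i,j\in V$. Since $\widehat{g(B)}$ is compact, the maps $u^\varepsilon$ subconverge, as $\varepsilon\to0$, to the required extension.
\end{proof}

\section{Proofs of the extension theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Set $\Lambda=K\cdot M_p^c(X)\cdot L$ and fix $a_0\in A$. Let $\mathcal F$ be the set of finite subsets of $X$ which contain $a_0$. For $V\in\mathcal F$, Proposition~\ref{prop:finite} gives a $\Lambda$-Lipschitz map $u_V\colon V\to\widehat{f(V\cap A)}$ which agrees with $f$ on $V\cap A$. Set $u_V=f(a_0)$ outside of $V$.

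Choose an ultrafilter $\mathcal U$ on $\mathcal F$ which contains $\{V\in\mathcal F:x\in V\}$ for every $x\in X$. We have $d(u_V(x),f(a_0))\leq\Lambda\,d(x,a_0)$, so the family $(u_V(x))_{V}$ defines a point $u(x)\in Y_{\mathcal U}$. The map $u\colon X\to Y_{\mathcal U}$ is a $\Lambda$-Lipschitz extension of $f$. This proves the last statement.

In case (2), compose $u$ with a $1$-Lipschitz retraction onto $Y$. In case (1), let $C$ be the closure of $f(A)$. All maps $u_V$ take values in the compact set $\widehat C\subset Y$, hence so does $u$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:npss}]
By \cite{BCL94}, the space $L^r$ satisfies \eqref{eq:smooth} with $S^2=r-1$, and in $L^q$ we have
$$\|x+y\|^2+\|x-y\|^2\geq2\|x\|^2+2(q-1)\|y\|^2 .$$
The latter inequality shows that $s\mapsto\|x+sy\|^2-(q-1)s^2\|y\|^2$ is convex. Geodesics in $L^q$ are segments, so \eqref{eq:convex} holds with $p=2$ and $K^{-2}=q-1$. Now apply Proposition~\ref{prop:type} and case (2) of Theorem~\ref{thm:main}.
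\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:disc}]
The first statement is case (1) of Theorem~\ref{thm:main} for $X=\R^{n+1}$.

For the second, let $X$ be the round $2$-sphere of radius $l/2\pi$ with its intrinsic metric. The curve defines a $1$-Lipschitz map on a great circle of $X$. By Proposition~\ref{prop:type} and Theorem~\ref{thm:main}, it has a $K$-Lipschitz extension to a hemisphere. The hemisphere has area $l^2/2\pi$, and a $K$-Lipschitz map multiplies Hausdorff area by at most $K^2$.
\end{proof}

\section{Filling cycles}\label{sec:currents}
In this section $Y$ is $2$-uniformly convex with constant $K$, and $k\geq1$. We fix an isometric embedding of $Y$ into a Banach space $E$.

\subsection{Integral currents}
A \emph{cycle} is an integral current without boundary. We denote the mass measure of a current $T$ by $\|T\|$. We will use the following facts from \cite{AK00} and \cite{Wen05}.

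\begin{enumerate}
\item[(a)] Limits in mass of integer rectifiable currents are integer rectifiable. An integer rectifiable current whose boundary has finite mass is integral.
\item[(b)] Let $T$ be a cycle and set $\beta(r)=\|T\|(B(y,r))$. For almost all $r$, the restriction $U=T\llcorner B(y,r)$ is integral and $\M(\partial U)\leq\beta'(r)$.
\item[(c)] Let $T$ be a $k$-cycle supported in a compact set $Z$. Let $H$ be a map from $[0,1]\times Z$ to a complete metric space which is $a$-Lipschitz in the first variable and $b$-Lipschitz in the second. Then $H(1,\cdot)_\#T-H(0,\cdot)_\#T$ bounds an integral current of mass at most $(k+1)\,a\,b^k\,\M(T)$.
\item[(d)] Every $k$-cycle $T$ in $E$ bounds an integral current in $E$ of mass at most $D_k\,\M(T)^{1+1/k}$, where $D_k$ depends only on $k$.
\end{enumerate}

Convergence in mass implies weak convergence of the boundaries. Hence (a) has the following consequence.

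\begin{enumerate}
\item[(e)] Let $T$ be a cycle in $Y$ and let $S_n$ be integer rectifiable currents in $Y$ which converge in mass to $S$. If $T-\partial S_n=\partial Q_n$ for currents $Q_n$ in $E$ with $\M(Q_n)\to0$, then $S$ is integral and $\partial S=T$.
\end{enumerate}

\subsection{Cycles with small covering numbers}
The next lemma replaces the cone construction. The use of finitely many distance functions as coordinates is borrowed from \cite{JL84}.

\begin{lem}\label{lem:cone}
Let $Z\subset Y$ be compact and let $\rho>0$ satisfy $\diam Z\leq\rho$. Assume that, for all $j\geq0$, every $2^{-j}\rho$-separated subset of $Z$ has at most $N\cdot2^{jk}$ points. Then every $k$-cycle $R$ supported in $Z$ bounds an integral current in $Y$ of mass at most $C\rho\,\M(R)$, where $C=C(k,K,N)$.
\end{lem}

\begin{proof}
We denote by $C$ various constants depending only on $k$, $K$ and $N$. Put $r_j=2^{-j}\rho$. Let $Z_0$ consist of one point of $Z$, and for $j\geq1$ let $Z_j$ be a maximal $r_j$-separated subset of $Z$.

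Set $s_j=2+\log|Z_j|$ and $E_j=\ell^{s_j}(Z_j)$. By \cite{BCL94} and Proposition~\ref{prop:type}, we have $M_2^c(E_j)\leq\sqrt{s_j-1}\leq C\sqrt{j+1}$. The map
$$\varphi_j\colon Z\to E_j,\qquad\varphi_j(z)=\big(d(z,a)\big)_{a\in Z_j},$$
is $e$-Lipschitz, and it does not decrease distances between points of $Z_j$. Theorem~\ref{thm:main} gives a $C\sqrt{j+1}$-Lipschitz map $g_j\colon E_j\to Y$ such that $\pi_j=g_j\circ\varphi_j$ fixes $Z_j$ pointwise. We take $g_0$ to be constant. For all $z\in Z$ we then have
\begin{equation}\label{eq:close}
d(\pi_j(z),z)\leq C\sqrt{j+1}\cdot r_j .
\end{equation}

Consider the $\ell^2$-sum $X_j=E_j\oplus E_{j+1}\oplus\R$. Squared distances add up, so $M_2^c(X_j)\leq C\sqrt{j+1}$. Define $\iota_j\colon[0,1]\times Z\to X_j$ by
$$\iota_j(t,z)=\big(\varphi_j(z),\varphi_{j+1}(z),t\,r_j\big).$$
On the compact set $\iota_j(\{0,1\}\times Z)$, define a map $f_j$ by
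$$f_j(v,v',0)=g_j(v),\qquad f_j(v,v',r_j)=g_{j+1}(v').$$
It is $C\sqrt{j+1}$-Lipschitz on each of the two levels. For points on different levels, \eqref{eq:close} gives
$$d(\pi_j(z),\pi_{j+1}(z'))\leq C\sqrt{j+1}\,\big(\|\varphi_j(z)-\varphi_j(z')\|+r_j\big).$$
Thus $f_j$ is $C\sqrt{j+1}$-Lipschitz. By Theorem~\ref{thm:main} it has a $C(j+1)$-Lipschitz extension $X_j\to Y$. The composition of this extension with $\iota_j$ is a homotopy from $\pi_j$ to $\pi_{j+1}$. By (c) we find $S_j\in\I_{k+1}(Y)$ with
$$\partial S_j=(\pi_{j+1})_\#R-(\pi_j)_\#R,\qquad\M(S_j)\leq C(j+1)^{k+1}\,r_j\,\M(R).$$

The series $S=\sum_{j\geq0}S_j$ converges in mass, and $\M(S)\leq C\rho\,\M(R)$. Since $\pi_0$ is constant, the sum of the first $n$ terms has boundary $(\pi_n)_\#R$. Apply (c) to the affine homotopy in $E$ between $\pi_n$ and the inclusion of $Z$. By \eqref{eq:close}, the cycle $R-(\pi_n)_\#R$ bounds a current in $E$ of mass at most $C(n+1)^{(k+1)/2}\,r_n\,\M(R)$. This tends to $0$, and (e) finishes the proof.
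\end{proof}

\subsection{Splitting off small cycles}
We reduce the general case to Lemma~\ref{lem:cone} by a variant of the decomposition arguments in \cite{Gro83} and \cite{Wen05}. As in \cite{AK00}, Ekeland's variational principle provides the lower density bound.

\begin{lem}\label{lem:split}
Assume that $k=1$ or that Theorem~\ref{thm:currents} holds in dimension $k-1$. Then every $k$-cycle $T$ in $Y$ of mass $m$ can be written as $T=\partial S+\sum_iT_i$, with $S\in\I_{k+1}(Y)$ and countably many cycles $T_i$, such that
$$\M(S)\leq C(k,K)\,m^{1+\frac1k},\qquad\M(T_i)\leq6^{-k}m,\qquad\sum_i\M(T_i)\leq3m .$$
\end{lem}

\begin{proof}
We may assume $m>0$. Call a $k$-cycle \emph{small} if its mass is at most $6^{-k}m$. For a $k$-cycle $W$, let $\nu(W)\in[0,\infty]$ be the infimum of $\sum\M(W_i)$ over all representations $W=\sum W_i$ by small cycles with summable masses. Then $\nu$ is symmetric and countably subadditive, and $\nu\geq\M$.

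Consider the set of cycles $R$ with $\nu(T-R)<\infty$. By (a), it is complete for the metric $\nu(R-R')$, and $\M$ is continuous on it. Ekeland's principle \cite{Eke74} gives a cycle $R$ with
\begin{equation}\label{eq:ekeland}
\M(R)+\tfrac12\,\nu(T-R)\leq m,\qquad\M(R)\leq\M(R')+\tfrac12\,\nu(R-R')
\end{equation}
for all cycles $R'$. By the first inequality, $T-R$ is a sum of small cycles of total mass at most $3m$. It remains to fill $R$. All constants below depend only on $k$ and $K$.

Let $y\in\spt R$ and $\beta(r)=\|R\|(B(y,r))$. Consider a radius $r>0$ as in (b) with $2\beta(r)\leq6^{-k}m$, and set $U=R\llcorner B(y,r)$. Let $F\in\I_k(Y)$ satisfy $\partial F=\partial U$ and $\M(F)\leq\beta(r)$. Then $U-F$ is small, and \eqref{eq:ekeland} applied to $R'=R-U+F$ yields
$$0\leq-\beta(r)+\M(F)+\tfrac12\big(\beta(r)+\M(F)\big).$$
Hence $\beta(r)\leq3\M(F)$. This conclusion is trivially true if $\M(F)>\beta(r)$, so it holds for every filling $F$ of $\partial U$.

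If $k=1$, it follows that $\partial U\neq0$, and so $\beta'(r)\geq\M(\partial U)\geq1$. If $k\geq2$, our assumption gives $\beta(r)\leq C\beta'(r)^{k/(k-1)}$. In both cases the derivative of $\beta^{1/k}$ is bounded below by a positive constant at almost every $r$ with $2\beta(r)\leq6^{-k}m$. With $\rho=m^{1/k}$, we conclude that there is $c>0$ such that
$$\|R\|(B(y,r))\geq c\,r^k\qquad\text{for all }y\in\spt R,\ 0<r\leq\rho .$$

Since $\M(R)\leq\rho^k$, every $r$-separated subset of $\spt R$ with $r\leq\rho$ has at most $N(\rho/r)^k$ points, where $N=2^k/c$. In particular, $\spt R$ is compact and is covered by at most $N$ balls of radius $\rho$.

Call two points of $\spt R$ equivalent if they are joined by a finite chain in $\spt R$ with steps shorter than $\rho$. There are at most $N$ equivalence classes. They have mutual distance at least $\rho$ and diameter at most $(3N+2)\rho$. For each class $Z$, the restriction $R\llcorner Z$ is therefore a cycle, and Lemma~\ref{lem:cone} applies with $(3N+2)\rho$ in place of $\rho$. Adding the fillings, we obtain $S$ with $\partial S=R$ and $\M(S)\leq C\rho\,m$.
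\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:currents}]
We argue by induction on $k$, so Lemma~\ref{lem:split} is available. Let $m=\M(T)$. The cycles $T_i$ in that lemma satisfy
$$\sum_i\M(T_i)^{1+\frac1k}\leq\tfrac16\,m^{\frac1k}\cdot3m=\tfrac12\,m^{1+\frac1k}.$$
Apply the lemma to each $T_i$ and iterate. After $n$ rounds we have $T=\partial S_n+\sum_\alpha T_\alpha$, with countably many cycles $T_\alpha$ such that
$$\sum_\alpha\M(T_\alpha)\leq3^nm,\qquad\sum_\alpha\M(T_\alpha)^{1+\frac1k}\leq2^{-n}m^{1+\frac1k}.$$
Here $S_0=0$, the currents $S_n$ are integer rectifiable, and
$$\M(S_{n+1}-S_n)\leq C\,2^{-n}m^{1+\frac1k}.$$
Thus $S_n$ converges in mass to a current $S$ with $\M(S)\leq2C\,m^{1+1/k}$. By (d), the cycle $\sum_\alpha T_\alpha$ bounds a current in $E$ of mass at most $D_k2^{-n}m^{1+1/k}$. By (e), the current $S$ is integral and $\partial S=T$.
\end{proof}

\section{Examples and Questions}\label{sec:examples}

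\begin{example}
A complete CAT(1) space of diameter less than $\pi/2$ is $2$-uniformly convex, with a constant depending only on the diameter \cite{Oht07}. Small spherical caps show that such a space need not be Busemann convex. For fixed $K$, the class of $2$-uniformly convex spaces is closed under taking closed convex subsets, $\ell^2$-products and ultralimits. None of our constants depends on a dimension of $Y$.
\end{example}

For $p>2$, Theorem~\ref{thm:main} is a statement about H\"older maps.

\begin{example}
The definition gives $M_p^c(X,d^{2/p})=M^c_2(X)^{2/p}$. Hence, under condition (1) or (2), maps which are H\"older of exponent $2/p$ extend from subsets of a Hilbert space to a $p$-uniformly convex target at the cost of the factor $K$. The exponent cannot be increased, already for the target $L^p$, see \cite{Nao01}.
\end{example}

The ultrapower enters only in the passage from finite to infinite sets.

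\begin{quest}
Can conditions (1) and (2) be omitted from Theorem~\ref{thm:main}?
\end{quest}

One can define $2$-uniformly smooth geodesic spaces by reversing \eqref{eq:convex} for $p=2$ and replacing $K^{-2}$ by $S^2$, cf.\ \cite{Oht09}. Proposition~\ref{prop:type} covers the linear case and the case $S=1$, by two unrelated arguments.

\begin{quest}
Is $M_2^c(X)$ finite for every $2$-uniformly smooth geodesic space $X$?
\end{quest}

Finally, the constant in Lemma~\ref{lem:cone} depends on covering numbers, which it does not in Banach spaces or CAT(0) spaces.

\begin{quest}
Does every compactly supported $k$-cycle $T$ in a $2$-uniformly convex space bound a current of mass at most $C(k,K)\cdot\diam(\spt T)\cdot\M(T)$?
\end{quest}

\end{document}
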